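\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\BMO}{\mathrm{BMO}}
\DeclareMathOperator*{\avg}{avg}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\begin{document}

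\title{Long-time behavior of a Hele-Shaw type problem with a nonlinear velocity law in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an exterior Hele-Shaw problem in dimensions $n\ge2$ whose free boundary moves with normal velocity $g(x,\nu)|Dv|^\eta$. Here $\eta>0$ is arbitrary, and $g$ is a random function of the position and the normal, bounded above and away from zero. Assuming only that $g$ is stationary ergodic, we prove that the rescaled wet region converges almost surely to a deterministic convex set, and that the pressure converges to the Green function of that set. No obstacle problem formulation is available. In its place we prove an estimate of Alexandrov--Bakelman--Pucci type, which shows that a front cannot be slowed down by a set of small density.
\end{abstract}

\section{Introduction}

This paper concerns the growth, for large times, of a wet region driven through a random medium by a source of pressure. Let $n\ge2$ and $\eta>0$. Let $K\subset\Om_0\subset\R^n$ be a compact set and a bounded open set with smooth boundaries, with the origin in the interior of $K$. The pressure $v\ge0$ formally solves
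\begin{equation}\label{HS}\tag{HS}
\left\{\begin{aligned}
-\Delta v&=0&&\text{in }\{v>0\}\setminus K,\\
v&=1&&\text{on }K,\\
v_t&=g(x,\nu,\omega)\,|Dv|^{1+\eta}&&\text{on }\partial\{v>0\},\\
v(\cdot,0)&=v_0,
\end{aligned}\right.
\end{equation}
where $\nu=-Dv/|Dv|$ is the outer normal. The continuous function $v_0$ equals $1$ on $K$, vanishes outside $\Om_0$ and is harmonic in between. Thus the boundary of the wet region $\Om_t=\{v(\cdot,t)>0\}$ has normal velocity $V=g|Dv|^\eta$. By the solution of \eqref{HS} we mean the one given by Perron's method, the least viscosity supersolution.

The medium $g$ is continuous in $(x,\nu)\in\R^n\times S^{n-1}$ and measurable in $\omega$, which ranges over a probability space with measure $\PP$. We assume that
\begin{equation}\label{assump}
0<m\le g\le M,\qquad g(x+y,\nu,\omega)=g(x,\nu,\tau_y\omega),
\end{equation}
where $(\tau_y)_{y\in\R^n}$ is a measurable, measure preserving, ergodic action. We make no assumption of mixing, symmetry, convexity in $\nu$ or small contrast $M/m$.

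The law $V=g(x)|Dv|$ describes Darcy flow with variable porosity. The laws with $\eta\ne1$ are the stable, expanding counterparts of the dielectric breakdown model \cite{NPW}. They join the Hele-Shaw problem to the first order motion $V=g(x,\nu)$, which is the case $\eta=0$.

For $V=g(x)|Dv|$ the large-scale behavior is well understood, because $\int_0^tv\,ds$ solves an obstacle problem \cite{EJ} in which $1/g$ enters linearly. Kim and Mellet \cite{KM} used this to prove homogenization in stationary ergodic media. Po\v z\'ar \cite{P11} proved that the wet region becomes a ball as $t\to\infty$, extending the result of Quir\'os and V\'azquez \cite{QV} for constant $g$. The obstacle problem is lost as soon as $\eta\neq1$ or $g$ depends on $\nu$. Methods based on the maximum principle were developed for periodic media by Kim \cite{K07} and Po\v z\'ar \cite{P15}. For general velocity laws in ergodic media, Turanova and Zhang proved homogenization in one dimension \cite{TZ1}, and well-posedness in higher dimensions \cite{TZ2}. It is not clear beforehand that ergodicity should suffice when $n\ge2$. Nonconvex Hamilton--Jacobi equations need not homogenize under this hypothesis \cite{Z,FS}, and the homogenization theorem \cite{AC} for nonconvex first order fronts assumes a finite range of dependence.

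Our main result, Theorem~\ref{main}, shows that ergodicity does determine the long-time behavior of \eqref{HS}, for every $\eta>0$ and in every dimension. Put $\alpha=1/(1+(n-1)\eta)$ and define $R(t)$ for large $t$ by
\begin{equation}\label{R}
t=\alpha R^{1/\alpha}\kappa(R)^{-\eta},\qquad
\kappa(R)=\begin{cases}\operatorname{cap}(K)&\text{if }n\ge3,\\ 2\pi/\log R&\text{if }n=2,\end{cases}
\end{equation}
where $\operatorname{cap}(K)$ is the Dirichlet integral of the capacitary potential of $K$ in $\R^n$. We find a deterministic bounded convex domain $W$ such that almost surely, for every $\e\in(0,1)$,
\[
(1-\e)R(t)W\subset\Om_t\subset(1+\e)R(t)W\qquad\text{for all large }t.
\]
The rescaled pressure converges to the Green function $G_W$ with pole at the origin. The domain $W$ is a weak solution of
\begin{equation}\label{limit}
x\cdot\nu=\bar g(\nu)\,|DG_W|^\eta\qquad\text{on }\partial W,
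\end{equation}
for an effective coefficient $\bar g$ defined in section~\ref{s:limit}.

Here is a heuristic reason for the difference between $\eta>0$ and $\eta=0$. The counterexamples for first order equations use long thin defects, of very small density, along which a corner of the solution is held. A Hele-Shaw front cannot be held in this way, because the pressure gradient blows up at a reentrant corner. The real task is to show that no set of small density can hold the front back, however it is distributed over the scales.

This is done in Theorem~\ref{density}. It says that if a supersolution is no faster than a given plane on a large scale, then the same is true, at all intermediate scales simultaneously, near each point of a set of positive density. The ergodic theorem places such \emph{contact points} everywhere, and the supersolutions attached to them are barriers at every large scale. Being planar, these barriers control only convex fronts. We therefore apply them to the convex hull of the wet region, and compare with a level set of its Green function.

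The combination of contact sets, an Alexandrov--Bakelman--Pucci estimate and the ergodic theorem comes from Caffarelli, Souganidis and Wang \cite{CSW}. It was adapted to free boundaries in periodic media in \cite{K07,P15}. We prove our estimate by constructing a test front one scale at a time, with a Fourier multiplier that depends on the current slope. This follows an idea in Uchiyama's constructive proof of the Fefferman--Stein decomposition \cite{U}. The formula for the flux through the test front is related to the asymptotic formulas of Kozlov and Maz'ya \cite{KoM}. Convex hulls are a familiar device in the Bernoulli problem; see Henrot and Shahgholian \cite{HSh}.

We do not prove homogenization for general nonconvex macroscopic data, and we do not know whether $\bar g$ is continuous. Neither is needed for the long-time limit.

Section~2 defines the solution and section~3 introduces the rescaling. Section~4 collects the consequences of explicit barriers. The effective coefficient is defined in section~5, and the density estimate is proved in section~6. Section~7 proves the convergence.

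\section{Hele-Shaw type problem}

\begin{notation}
We usually omit $\omega$. We write $B_r(X)$ for an open ball, $Q_L(X)=B_L(X)\times(-L,0]$, and $\avg_B$ for the mean over $B$. A dyadic number is an integer power of $2$. For a bounded convex domain $U\ni0$, the Green function $G_U$ solves $-\Delta G_U=\delta_0$ in $U$ and vanishes outside $U$.
\end{notation}

Since the velocity is positive, we work with functions that do not decrease in time. Otherwise the following is the usual notion of viscosity supersolution \cite{K07,P11}.

\begin{definition}\label{def}
Let $U\subset\R^n$ be open, let $I$ be an interval not containing its left endpoint, and let $a>0$ be continuous on $U\times S^{n-1}$. A function $w:U\times I\to[0,\infty)$ is a \emph{supersolution with coefficient $a$} if:
\begin{enumerate}
\item[(i)] $w$ is lower semicontinuous and nondecreasing in $t$;
\item[(ii)] $w(\cdot,t)$ is superharmonic in $\{w(\cdot,t)>0\}$ for each $t$;
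\item[(iii)] if $\phi$ is smooth, $\phi\le w$ near $(x_0,t_0)$ for $t\le t_0$, and $\phi=w=0$ and $D\phi\ne0$ at $(x_0,t_0)$, then at that point
\begin{equation}\label{fb}
\phi_t\ge a(x,-D\phi/|D\phi|)\,|D\phi|^{1+\eta}.
\end{equation}
\end{enumerate}
\end{definition}

Classical supersolutions are supersolutions. The class is closed under minima, and it grows when $a$ decreases. For $b,c,\lambda>0$,
\begin{equation}\label{scaling}
b\lambda^{-1}w(\lambda x,\lambda ct+t_0)\quad\text{is a supersolution with coefficient}\quad cb^{-\eta}a(\lambda x,\nu).
\end{equation}

\begin{lemma}\label{barrier}
Let $U$ be bounded. Let $w$ satisfy (i) on $\overline U\times[t_0,t_1]$ and be a supersolution in $U\times(t_0,t_1]$. Let $\phi$ be smooth on the closed cylinder, with $\Delta\phi\ge0$ where $\phi>0$. Assume that, where $\phi=0$, we have $D\phi\ne0$ and \eqref{fb} fails. If $\phi<w$ on the part of the parabolic boundary where $\phi\ge0$, then $\phi<w$ wherever $\phi\ge0$.
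\end{lemma}

\begin{proof}
Otherwise there is a first time $t_*>t_0$ and a point $x_*\in U$ at which $w\le\phi$. By monotonicity $\phi\le w$ up to and including $t_*$. By (iii) we have $\phi(x_*,t_*)>0$. The strong maximum principle gives $w=\phi$ on the component of $\{\phi(\cdot,t_*)>0\}\cap U$ containing $x_*$. Since $\phi$ is subharmonic there, this component has a boundary point where $\phi>0$. That point lies on $\partial U$, and $w\le\phi$ there by lower semicontinuity, a contradiction.
\end{proof}

\begin{lemma}\label{stable}
Let $w_j$ be uniformly bounded supersolutions in $U\times I$ with coefficients $a_j\to a$ locally uniformly. Then $w(x,t)=\liminf_{j\to\infty,\,(y,s)\to(x,t)}w_j(y,s)$ is a supersolution with coefficient $a$.
\end{lemma}

\begin{proof}
Property (i) is clear. Near a point where $w>0$, the $w_j$ are positive for large $j$, so (ii) follows from the mean value inequality and Fatou's lemma.

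Suppose that (iii) fails for $\phi$ at $(x_0,t_0)$, and put
\[
\tilde\phi=(1-\e)\phi+C\phi^2-|x-x_0|^2-(t-t_0)^2 .
\]
Take $\e$ small and $C$ large. In a small closed backward cylinder with top center $(x_0,t_0)$ we then have $\Delta\tilde\phi>0$, the reverse of \eqref{fb} holds strictly, and $\tilde\phi<w$ at every other point where $\tilde\phi\ge0$. By compactness, Lemma~\ref{barrier} applies to $\tilde\phi+\e'$ and $w_j$ for a small $\e'>0$ and all large $j$. Hence $w(x_0,t_0)\ge\e'$, a contradiction.
\end{proof}

Let $\cS$ be the class of functions $w\ge v_0$ that satisfy (i) on $\R^n\times(0,\infty)$ and are supersolutions with coefficient $g$ outside $K$. It contains the constant $1$. The \emph{solution} $v$ of \eqref{HS} is the lower semicontinuous envelope of $\inf\cS$. By Choquet's lemma, $v$ is the lower limit of a decreasing sequence in $\cS$. So $v\in\cS$ by Lemma~\ref{stable}, and $v$ is the least element of $\cS$. The next lemma expresses that $v$ is also a subsolution.

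\begin{lemma}\label{minimal}
\begin{enumerate}
\item[(a)] $v(\cdot,t)$ satisfies the sub-mean value inequality on balls outside $K$. In particular it obeys the maximum principle there.
\item[(b)] Let $U$ be bounded and open with $\overline U\cap K=\emptyset$, and let $0<t_0<t_1$. Let $w$ be a supersolution with coefficient $g$ in a cylinder containing $\overline U\times[t_0,t_1]$. If $v\le w$ on $U\times\{t_0\}$, and near $\partial U$ for $t_0\le t\le t_1$, then $v\le w$ in $U\times[t_0,t_1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $B$ be a ball with closure outside $K$, and let $\psi$ be $\e$ plus the Poisson integral of $v(\cdot,t_1)$ in $B$. Replace $v$ by $\min\{v,\psi\}$ in $B\times(0,t_1]$. The new function satisfies (i) and (ii), because $\liminf\psi\ge v(\cdot,t_1)$ on $\partial B$. It satisfies (iii), because it lies below $v$ and has the same zeros. It lies above $v_0$, which is subharmonic outside $K$. By minimality $v(\cdot,t_1)\le\psi$, and we let $\e\to0$.

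For (b), replacing $v$ by $\min\{v,w\}$ in $U\times(t_0,t_1]$ again gives an element of $\cS$.
\end{proof}

\section{Rescaling}

When the wet region has size $R$, the total flux out of $K$ is about $\kappa(R)$, so the front has speed of order $(\kappa(R)R^{1-n})^\eta$. This explains \eqref{R}. For large $t$, with $R=R(t)$, we set
\begin{equation}\label{rescaled}
v^t(x,\sigma)=\frac{R^{n-2}}{\kappa(R)}\,v\Big(Rx,\big(1+\tfrac\sigma\alpha\big)t\Big),\qquad\sigma>-\alpha .
\end{equation}
By \eqref{R} and \eqref{scaling}, $v^t$ is a supersolution with coefficient $g(Rx,\nu)$ outside $K/R$, and Lemma~\ref{minimal} holds for it with this coefficient. In every dimension, locally uniformly in $\sigma$,
\begin{equation}\label{rho}
\frac{R((1+\sigma/\alpha)t)}{R(t)}\to\rho(\sigma):=\Big(1+\frac\sigma\alpha\Big)^\alpha\qquad\text{as }t\to\infty .
\end{equation}
Note that $\rho(0)=\rho'(0)=1$.

\begin{lemma}\label{near}
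Let $U\ni0$ be a bounded convex domain. Let $\psi_\lambda$ be harmonic in $\lambda U\setminus K$, equal to $1$ on $K$ and to $0$ outside $\lambda U$. Then $\lambda^{n-2}\kappa(\lambda)^{-1}\psi_\lambda(\lambda x)\to G_U(x)$ as $\lambda\to\infty$, uniformly away from the origin.
\end{lemma}

\begin{proof}
The function $\psi_\lambda$ is the Green potential in $\lambda U$ of a positive measure on $\partial K$. By the scaling of the Green function, it is enough to show that the mass of this measure is $(1+o(1))\kappa(\lambda)$. For $n\ge3$ the mass is the capacity of $K$ relative to $\lambda U$, which tends to $\operatorname{cap}(K)$. For $n=2$ we use $\psi_\lambda(0)=1$ and $G_{\lambda U}=(2\pi)^{-1}\log\lambda+O(1)$ on $\partial K$.
\end{proof}

\section{Comparison with radially symmetric and planar solutions}

\begin{lemma}\label{radial}
There is a constant $C$ such that $B_{R(t)/C}\subset\Om_t\subset B_{CR(t)}$ for large $t$.
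\end{lemma}

\begin{proof}
Let $\phi$ be the radial harmonic function with $\phi=1$ on $|x|=b$ and $\phi=0$ on $|x|=r(t)$, where $r(0)=2b$. For large $r$, its gradient on $|x|=r$ is comparable to $\kappa(r)r^{1-n}$. If $\Om_0\subset B_b$ and $r'=M|D\phi|^\eta$, then $\min\{1,\phi_+\}\in\cS$. If $\overline B_{2b}$ lies in the interior of $K$ and $r'=\frac m2|D\phi/2|^\eta$, then Lemma~\ref{barrier} applies to $\phi/2$ outside $K$. In both cases $r(t)$ is comparable to $R(t)$.
\end{proof}

Let $W_*$ be the set of points having a neighborhood that lies in $\Om_t/R(t)$ for all large $t$. Let $W^*$ be the set of limits of sequences $x_j\in\Om_{t_j}/R(t_j)$ with $t_j\to\infty$. By Lemma~\ref{radial}, $W_*$ is open, $W^*$ is compact, and $0\in W_*\subset W^*$.

\begin{lemma}\label{limits}
Let $U\ni0$ be a bounded convex domain. The following hold as $t\to\infty$, locally uniformly for $x\ne0$ and $\sigma>-\alpha$.
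\begin{enumerate}
\item[(a)] If $U\subset W_*$, then $v^t(x,\sigma)\ge G_{\rho(\sigma)U}(x)-o(1)$.
\item[(b)] If $W^*\subset\overline U$, then $v^t(x,\sigma)\le G_{\rho(\sigma)U}(x)+o(1)$, and $\{v^t(\cdot,\sigma)>0\}$ lies within distance $o(1)$ of $\rho(\sigma)U$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $s$, the set $\Om_s$ contains $(1-\e)R(s)U$ in case (a), and is contained in $(1+\e)R(s)U$ in case (b). Compare $v(\cdot,s)$ with $\psi_\lambda$ for $\lambda=(1\mp2\e)R(s)$, using Definition~\ref{def}(ii) and Lemma~\ref{minimal}(a) respectively. Then apply Lemma~\ref{near} and \eqref{rho}, and let $\e\to0$.
\end{proof}

The next two lemmas concern supersolutions lying almost above a plane that moves with unit speed.

\begin{lemma}\label{fast}
For each $a_0>1$ there is $\theta>0$ with the following property. If $w$ is a supersolution in $Q_L(0)$ with coefficient at least $a_0$, and $w\ge t-x\cdot\nu-\theta L$ for a unit vector $\nu$, then $w(\cdot,0)>0$ on $\overline B_{\theta L}$.
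\end{lemma}

\begin{proof}
By \eqref{scaling} we may take $L=1$. Let $\Gamma$ be smooth on $\R^n$ with $\Gamma(y)=|y|^{-n}$ for $|y|\ge1/2$. On $\overline B_{1/2}\times[-1/8,0]$ put
\[
\phi=t-x\cdot\nu+\e\Big((1+8t)\,\Gamma\big(8x-(1+8t)\nu\big)-\tfrac12\Big).
\]
For small $\e$, the argument of $\Gamma$ has length more than $1/2$ wherever $\phi\ge0$, so $\Delta\phi\ge0$ there. Both $\phi_t$ and $|D\phi|$ are $1+O(\e)$, so \eqref{fb} fails. On the parabolic boundary $\phi\le t-x\cdot\nu-\e/4$, while $\phi(0,0)=\e/2$. Lemma~\ref{barrier} gives the claim for small $\theta$.
\end{proof}

\begin{lemma}\label{small}
Let $w$ be a supersolution in $Q_L(0)$ with coefficient at least $a_0>0$, and let $\ell\le L/20$. Suppose that $w\ge t-x\cdot\nu-\ell$ and that $w(Y,0)=0$ for some $|Y|\le\ell$. Then
\[
\avg_{B_\ell(-5\ell\nu)}w(\cdot,-\ell)\le C(n,\eta,a_0)\,\ell .
\]
\end{lemma}

\begin{proof}
Put $Z=-5\ell\nu$. The function $w(\cdot,-\ell)$ is positive, hence superharmonic, in $B_{3\ell}(Z)$. So its minimum $b$ on $\overline B_\ell(Z)$ is at least $2^{-n}$ times its mean there. On $\{\ell\le|x-Z|\le8\ell\}\times[-\ell,0]$ consider
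\[
\phi=\tfrac b2\,\ell^n\big(|x-Z|^{-n}-r(t)^{-n}\big),
\]
where $r$ increases linearly from $\ell/2$ to $7\ell$. Its zero set has speed $13/2$, and $|D\phi|\ge b/(C\ell)$ there. If $b/\ell$ were large, Lemma~\ref{barrier} would give $w(Y,0)>0$.
\end{proof}

\section{The limit problem}\label{s:limit}

We define the effective coefficient through the points at which some supersolution is as slow as a plane.

\begin{definition}
Let $|\nu|=1$, $c>0$ and $0<\delta<1$. A point $X$ is a \emph{$(\nu,c,\delta)$-contact point at scale $L$} if there is a supersolution $w$ in $Q_L(X)$ with coefficient $g/c$ such that
\[
w(x,t)\ge t-(x-X)\cdot\nu-\delta L,\qquad w(Y,0)=0\ \text{ for some }Y\in\overline B_{\delta L}(X).
\]
We write $\cA_L(\nu,c,\delta)$ for the event that the origin is such a point.
\end{definition}

We may replace $w$ by $\min\{w,2L\}$. Lemma~\ref{stable} then shows that the condition is closed under locally uniform convergence of $g$. Hence the event is measurable and the set of contact points is closed. Clearly
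\begin{equation}\label{mono}
\cA_L(\nu,c,\delta)\subset\cA_L(\nu',c',\delta')\qquad\text{if }c'\ge c\text{ and }\delta'\ge\delta+|\nu-\nu'|.
\end{equation}
We set
\[
\bar g(\nu)=\inf\Big\{c>0:\ \PP\Big(\liminf_{k\to\infty}\cA_{2^k}(\nu,c,\delta)\Big)>0\text{ for every }\delta\in(0,1)\Big\}.
\]
This function depends only on $n$, $\eta$ and the law of $g$. The example $w=(t-x\cdot\nu)_+$ shows that $\bar g\le M$, and Lemma~\ref{fast} shows that $\bar g\ge m$.

The following deterministic estimate is the main tool of the paper.

\begin{theorem}[Density of contact points]\label{density}
Let $c>0$ and $0<\delta<1$. There are $\theta,p>0$, depending only on $n,\eta,m/c$ and $\delta$, such that the following holds for all large $R$. Let $w$ be a supersolution in $Q_R(X_0)$ with coefficient $g/c$, and suppose that
\begin{equation}\label{touch}
w(x,t)\ge t-(x-X_0)\cdot\nu-\theta R,\qquad w(X_0,0)=0 .
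\end{equation}
Let $\cC$ be the set of points of $B_R(X_0)$ that are $(\nu,(1+\delta)c,\delta)$-contact points at every dyadic scale $L\in[4/\delta,\theta R]$. Then $|\cC|\ge pR^n$.
\end{theorem}

We prove it in section~\ref{s:density}. The next corollary is the only place where ergodicity is used.

\begin{corollary}\label{ergodic}
For almost every $\omega$, the following hold for all $\nu$ and $c$.
\begin{enumerate}
\item[(a)] If $c<\bar g(\nu)$, there is $\theta>0$ such that, for every $A$ and all large $R$, no supersolution in $Q_R(X_0)$ with coefficient $g/c$ and $|X_0|\le AR$ satisfies \eqref{touch}.
\item[(b)] If $c>\bar g(\nu)$, then for all $\delta,\e,A$ and all large $R$, each ball $B_{\e R}(X)$ with $|X|\le AR$ contains a point that is a $(\nu,c,\delta)$-contact point at every dyadic scale $L\ge R$.
\end{enumerate}
\end{corollary}

\begin{proof}
For an event $\cA$, the ergodic theorem \cite[Theorem 7.2]{JKO} says that almost surely the proportion of points $X\in RB$ with $\tau_X\omega\in\cA$ tends to $\PP(\cA)$ as $R\to\infty$, for every ball $B$. Fix a countable dense set of triples $(\tilde\nu,\tilde c,\tilde\delta)$. We take $\omega$ for which this holds for all the events $\bigcap_{k_1\le k<k_2}\cA_{2^k}(\tilde\nu,\tilde c,\tilde\delta)$, with $k_2\le\infty$.

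(a) Choose $c'\in(c,\bar g(\nu))$, and $\delta'$ such that $\liminf_k\cA_{2^k}(\nu,c',\delta')$ is a null event. By \eqref{mono} there are a triple in the dense set and $\delta>0$ with
\[
\cA_L(\nu,(1+\delta)c,\delta)\subset\cA_L(\tilde\nu,\tilde c,\tilde\delta)\subset\cA_L(\nu,c',\delta')\qquad\text{for all }L.
\]
The intersection of the middle events over dyadic $L\in[4/\delta,L_2]$ has probability tending to $0$ as $L_2\to\infty$. Therefore the set $\cC\subset B_{(A+1)R}$ of Theorem~\ref{density} has measure $o(R^n)$, and \eqref{touch} is impossible.

(b) Choose $c'\in(\bar g(\nu),c)$ and a triple in the dense set with
\[
\cA_L(\nu,c',\delta/4)\subset\cA_L(\tilde\nu,\tilde c,\tilde\delta)\subset\cA_L(\nu,c,\delta)\qquad\text{for all }L.
\]
For some $k_1$, the intersection of the middle events over dyadic $L\ge2^{k_1}$ has positive probability. Apply the ergodic theorem to finitely many balls of radius $\e/2$ covering $\overline B_A$.
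\end{proof}

\section{Density of contact points}\label{s:density}

We now prove Theorem~\ref{density}. Supposing that $\cC$ is small, we construct a front that is almost flat at every point and every scale, and whose flux is very large on $\cC$. The first zero of $w$ reached by this front will lie in $\cC$ because of the flatness, and outside $\cC$ because of the flux.

We take $X_0=0$ and $\nu=e_n$. In this section points of space are written $X=(x,x_n)$ with $x\in\R^{n-1}$. The front is a graph $x_n=h(\zeta)$ over $\zeta=(x,t)\in\R^n$, and its gradient is written $z=(z',z_n)=(D_xh,h_t)$. The symbol $\nabla$ applied to a function of $\zeta$ includes the time derivative. Constants $C$, and those implicit in $O(\cdot)$, depend only on $n,\eta,m/c,\delta$. The parameter $\e$ is small in terms of these constants, and $\theta$ and $p$ are chosen after $\e$. We fix $R_0=2^{N+1}\in(R/16,R/8]$.

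\subsection{The test front}

Put $s_*=1+\max\{0,\log(2c/m)\}$ and
\[
H(z)=\frac{z_n-1+b_*|z'|^2}{\eta},\qquad \Phi(z)=\eta H(z)-\log z_n\ge0\quad(z_n>0).
\]
The sets $\cZ_i=\{\Phi\le s_*+i\}$ are compact and convex, and contain $(0,1)$ in their interior for $i\ge0$. We fix $b_*$ so large that $|z'|\le\delta/8$ on $\cZ_3$. Let $\chi$ be a Lipschitz function with values in $[0,1]$, equal to $1$ on $\cZ_1$ and to $0$ outside $\cZ_2$.

With $\sigma_n=|S^{n-1}|$, define
\[
\Lambda_{z'}\vp(x)=\frac2{\sigma_n}\,\mathrm{p.v.}\!\int_{\R^{n-1}}\frac{\vp(x)-\vp(x+y)}{(|y|^2+(z'\cdot y)^2)^{n/2}}\,dy,\qquad
\cL_z=\Lambda_{z'}+\nabla H(z)\cdot\nabla .
\]
Here $\Lambda_0=(-\Delta_x)^{1/2}$. By a linear change of variables, $\Lambda_{z'}$ has symbol $|B^{-1}\xi|/\det B$, where $B=(I+z'\otimes z')^{1/2}$. The symbol $\Sigma_z(\xi,\tau)$ of $\cL_z$ vanishes only at the origin: its real part is positive for $\xi\ne0$, and $\Sigma_z(0,\tau)=i\tau/\eta$.

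Let $T_z$ be the function whose Fourier transform is $-1/\Sigma_z$ times a fixed even cutoff in $C_c^\infty(\R^n\setminus\{0\})$, equal to $1$ for $1\le|(\xi,\tau)|\le4$. Put
\[
\Psi'(x)=(1+|x|)^{-n+1/2},\qquad\Psi(x,t)=\Psi'(x)(1+|t|)^{-2}.
\]
Then
\begin{equation}\label{kernel}
|\nabla^lT_z|+|\nabla^l\partial_zT_z|\le C\Psi\qquad(l\le2,\ z\in\cZ_2).
\end{equation}
Indeed, each of the corresponding multipliers is smooth away from $\xi=0$. Subtract its value at $\xi=0$ times a cutoff in $\xi$, which contributes a Schwartz kernel. The remainder has $\partial_\xi^a\partial_\tau^b$-derivatives of size $O(|\xi|^{1-|a|})$. Its part with $|\xi|\sim2^{-i}$ therefore has a kernel bounded by $C2^{-in}(1+2^{-i}|x|)^{-n-1}(1+|t|)^{-2}$. Summing over $i$ gives \eqref{kernel}.

Let $F$ be a bounded continuous function of $\zeta$ with $\|F\|_{\BMO}\le\e$. It will be chosen in section~\ref{s:forcing}. Let $S_j$ be the Fourier multiplier $\hat S(2^j\,\cdot)$, where $\hat S$ is smooth and radial, equal to $1$ on $B_1$ and to $0$ outside $B_2$. Put $F_j=S_{j-1}F-S_jF$. We use the standard estimates \cite[Chapter IV]{St}
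\begin{equation}\label{bmo}
\Big|S_jF(\zeta)-\avg_{B_{2^j}(\zeta)}F\Big|+|F_j|+2^j|\nabla F_j|\le C\e,\qquad
\avg_{B_r(\zeta)}\sum_{2^j\le r}F_j^2\le C\e^2 .
\end{equation}
Let $\Psi_j$ and $\Psi'_j$ be the dilates of $\Psi$ and $\Psi'$ by $2^j$ that preserve their integrals. Define
\[
\beta_j=(\Psi_j*F_j^2)^{1/2}\quad(1\le j\le N),\qquad\beta_{N+1}=\e .
\]
Then $\beta_j\le C\e$, and the values of $\beta_j$ at points within distance $C2^j$ are comparable. Since $\Psi_j'*\Psi_i'\le C\Psi_i'$ for $j\le i$, we also have
\begin{equation}\label{slice}
\int\Psi'_j(y)\beta_i(x+y,t)^2dy\le C\beta_i(x,t)^2\qquad(j\le i).
\end{equation}
In particular,
\begin{equation}\label{slice2}
\avg_{|y|\le 2^{k+2}}\beta_i(x+y,t)^2\le C2^{(k-i)/2}\beta_i(x,t)^2\qquad(k\ge i).
\end{equation}

We build the front from the largest scale down. Let
\[
\vp_{N+1}(\zeta)=(C_0+2)\,\e R_0\,b(\zeta/R_0),
\]
where $b$ is smooth, $|b|\le1$, $b(0)=1$ and $b=-1$ outside $B_1$. The constant $C_0$ is fixed below. Given $\vp_i$ for $i>j$, put
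\[
h_j=t+\sum_{j<i\le N+1}\vp_i,\qquad z_j=\nabla h_j,\qquad\chi_j=\min_{j\le i\le N}\chi(z_i).
\]
We also set $z_{N+1}=(0,1)$ and $\chi_{N+1}=1$. For $1\le j\le N$ define
\begin{equation}\label{phi}
\vp_j=\sum_{a\in2^j\Z^n}\pi\big(2^{-j}(\,\cdot-a)\big)\,\chi_j(a)\;T_{j,z_j(a)}*F_j,\qquad T_{j,z}=2^{j(1-n)}T_z(2^{-j}\,\cdot).
\end{equation}
Here $\pi\ge0$ is smooth, supported in $(-1,1)^n$, and its integer translates sum to $1$. Terms with $\chi_j(a)=0$ are omitted. The test front is $h=h_0$.

By construction $\cL_z(T_{j,z}*F_j)=-F_j$. By \eqref{kernel} and the Cauchy--Schwarz inequality,
\begin{equation}\label{size}
|\nabla^l\vp_j|\le C2^{j(1-l)}\beta_j\qquad(l\le2).
\end{equation}
For $j\le N$ this bound does not depend on the larger scales. We may therefore fix $C_0$ so that $|\sum_{j\le N}\vp_j|\le C_0\e R_0$. Then \eqref{size} holds for $j=N+1$ too, and
\begin{equation}\label{top}
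|h-t|\le C_1\e R_0,\qquad h(0)>0,\qquad h\le t-2\e R_0\ \text{ for }|\zeta|\ge R_0,
\end{equation}
with $C_1=2C_0+2$. Summing \eqref{size} gives
\begin{equation}\label{flat}
|h-h_j|\le C\e2^j,\qquad|z_{j-1}-z_j|+2^j|\nabla z_j|\le C\e .
\end{equation}

\begin{lemma}\label{trap}
We have $z_j(\zeta)\in\cZ_3$ for all $j$ and $\zeta$.
\end{lemma}

\begin{proof}
Let $C_2\e$ bound $|z_{i-1}-z_i|$ and the oscillation of $z_i$ on balls of radius $\sqrt n\,2^{i+1}$. Suppose that $\dist(z_i(\zeta),\cZ_2)>C_2\e$ for some $i$, and take the largest such $i$. This distance is then at most $2C_2\e$. Moreover $\chi_j=0$ within distance $\sqrt n\,2^{i+1}$ of $\zeta$ for all $j\le i$. So $\vp_j$ vanishes near $\zeta$ for $j\le i$, and $z_j(\zeta)=z_i(\zeta)$ for these $j$. Thus every $z_j(\zeta)$ is within $2C_2\e$ of $\cZ_2$.
\end{proof}

In particular $|D_xh|\le\delta/8$ and $1/C\le h_t\le C$.

\subsection{The flux through the test front}

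\begin{proposition}\label{flux}
There is a constant $C_*$ with the following property. Let $\zeta=(y,t)$ and $0\le k\le N$, and suppose that $\chi_{k+1}(\zeta)=1$. Put $X_*=(y,h(\zeta))$ and $\Om=\{x_n<h(x,t)\}$. Let $u$ be harmonic in $\Om\cap B_{4R_0}(X_*)$ with boundary values $(t-x_n-C_1\e R_0)_+$, and zero outside $\Om$. Then, with $\mathbf e=(z_k'(\zeta),-1)$,
\begin{equation}\label{lower}
u(X)\ge q\Big(\frac{\mathbf e}{|\mathbf e|}\cdot(X-X_*)-C\e^{1/n}2^k\Big)\qquad\text{in }B_{2^{k+1}}(X_*),
\end{equation}
where
\[
\log q=H(z_k(\zeta))+\sum_{k<j\le N}\big(F_j-C_*\beta_j^2\big)(\zeta)-C\e .
\]
\end{proposition}

\begin{proof}
The time $t$ is fixed, and we translate so that $X_*=0$. We regard $h$, $h_j$ and $\vp_j$ as functions of $x$, with $h(0)=0$. When no argument is shown, $z_j$ and $\beta_j$ are evaluated at $\zeta$. Put
\[
\gamma_j=\sum_{i=1}^{N+1}2^{-|i-j|/4}\beta_i .
\]
Then $\gamma_j\le C\e$, $\gamma_{j\pm1}\le2^{1/4}\gamma_j$ and $\gamma_{N+1}\ge\e$. Also
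\begin{equation}\label{gamma}
\sum_{k\le j\le N+1}\gamma_j^2\le C\sum_{k<j\le N}\beta_j^2+C\e^2 .
\end{equation}
At the scale $r=2^j$, $0\le j\le N+1$, we write
\[
\mathbf e_j=(z_j',-1),\qquad\ell_j(X)=\mathbf e_j\cdot X,\qquad\|f\|_j^2=r^{-n-2}\int_{\Om\cap B_{4r}}f^2 .
\]
Let $\vartheta$ be a smooth nonincreasing function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\medskip\noindent\emph{Step 1: approximate solutions.} Put
\[
\Theta_j(X)=h_j(x)-h_j(0)-z_j'\cdot x+\sum_{i\le j}\Big(\vp_i(x)\,\vartheta\big(2^{-i}|x_n-h(x)|\big)-\vp_i(0)\Big).
\]
On $\partial\Om$ we have $\Theta_j=h-z_j'\cdot x=-\ell_j$. In $B_{4r}$, the first three terms together have gradient at most $C\sum_{i>j}2^{j-i}\beta_i$. The $i$-th summand has gradient at most $C\beta_i(x,t)$, supported in a layer of thickness $2^{i+2}$. By \eqref{slice2}, the root mean square of this gradient is at most $C2^{(i-j)/4}\beta_i$. The functions themselves are estimated in the same way, and we obtain
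\begin{equation}\label{Theta}
\avg_{B_{4r}}\big(|D\Theta_j|^2+r^{-2}\Theta_j^2\big)+r^{-2}\avg_{|x|<4r}(h-z_j'\cdot x)^2\le C\gamma_j^2 .
\end{equation}
Let $u_j$ be harmonic in $\Om\cap B_{4r}$ with the boundary values of $\ell_j+\Theta_j$. It vanishes on $\partial\Om$. By Dirichlet's principle and Poincar\'e's inequality,
\begin{equation}\label{uj}
\|u_j-\ell_j\|_j+r\|Du_j-\mathbf e_j\|_j\le C\gamma_j .
\end{equation}

\noindent\emph{Step 2: $u$ is close to a plane at every scale.} We claim that there are $q_j>0$, with $q_{N+1}=1$, such that
\begin{equation}\label{excess}
\|u-q_ju_j\|_j\le Cq_j\gamma_j .
\end{equation}
For $j=N+1$ this holds because $|u-(-x_n)_+|\le C\e R_0$, by \eqref{top} and the maximum principle.

Fix an integer $i\ge2$. If $\e$ is small in terms of $i$, and $f$ is harmonic in $\Om\cap B_{4r}$ and vanishes on $\partial\Om$, then there is a number $b$ with
\[
|b|\le C\|f\|_j,\qquad\|f-b\ell_j\|_{j-i}\le C2^{-i}\|f\|_j,
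\]
where $C$ is independent of $i$. This follows by compactness. Indeed, by \eqref{flat} the boundary of $\Om$ is within $C\e r$ of $\{\ell_j=0\}$ in $B_{4r}$. Normalize $r=\|f\|_j=1$ and extend $f$ by zero. Caccioppoli's inequality gives compactness in $L^2_{\rm loc}$. Any limit as $\e\to0$ is harmonic in a half-ball and vanishes on its flat side, and Taylor's formula applies to it.

Suppose that \eqref{excess} holds at $j$ with a constant $C_3$. Apply the above to $f=u-q_ju_j$ and put $q_{j-i}=q_j+b$. For small $\e$ we have $|b|\le q_j/2$. Write
\[
u-q_{j-i}u_{j-i}=(f-b\ell_j)+b(\ell_j-u_{j-i})+q_j(u_j-u_{j-i}).
\]
By \eqref{uj} and $|\mathbf e_j-\mathbf e_{j-i}|\le C(i)\gamma_j$, the norm $\|\cdot\|_{j-i}$ of this function is at most
\[
\big(C2^{-i}C_3+C(i)\big)q_j\gamma_j\le\big(C2^{-3i/4}C_3+C(i)\big)q_{j-i}\gamma_{j-i}.
\]
Choosing first $i$, then $C_3$, then $\e$, we recover \eqref{excess} at $j-i$ with the same $C_3$. The intermediate indices follow with a larger constant.

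From \eqref{uj}, \eqref{excess} and Caccioppoli's inequality we get
\begin{equation}\label{grad}
\|u-q_j\ell_j\|_j^2+r^{-n}\int_{\Om\cap B_{3r}}|Du-q_j\mathbf e_j|^2\le Cq_j^2\gamma_j^2 .
\end{equation}
Take $j=k$, and let $X\in B_{2r}$ with $\ell_k(X)\ge\e^{1/n}r$. The mean value property on the ball of radius $\e^{1/n}r/4$ about $X$ gives $|u-q_k\ell_k|(X)\le Cq_k\e^{1/2}r$. At the other points of $B_{2r}$ we use $u\ge0$. This proves \eqref{lower} for every $0<q\le q_k|\mathbf e_k|$. It remains to bound $q_k|\mathbf e_k|$ from below.

\medskip\noindent\emph{Step 3: the change of the flux between two scales.} For $j\in\Z$ define the radial functions
\[
\mu_j=\operatorname{div}\Big(\frac{(1-\vartheta(2^{-j}|X|))\,X}{\sigma_n|X|^n}\Big),\qquad
J_j=\frac{\vartheta(2^{-j}|X|)-\vartheta(2^{1-j}|X|)}{\sigma_n|X|^n}.
\]
Both are supported in $\overline B_{2r}$, and $\int\mu_j=1$. Moreover $\mu_{j-1}-\mu_j=\operatorname{div}(J_jX)$, and $J_jX$ is the gradient of a compactly supported smooth function. Put $A_j=\int\mu_j\,Du$. By \eqref{Theta} and \eqref{grad}, both $A_j$ and $A_{j-1}$ equal $q_j(\mathbf e_j/2+O(\gamma_j))$. Hence
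\begin{equation}\label{log}
\log|A_{j-1}|-\log|A_j|=\frac{2\,\mathbf e_j\cdot(A_{j-1}-A_j)}{q_j|\mathbf e_j|^2}+O(\gamma_j^2).
\end{equation}
We integrate by parts twice, and then use twice that $J_j(\ell_j+\Theta_j)$ vanishes on $\partial\Om$:
\begin{align*}
\mathbf e_j\cdot(A_{j-1}-A_j)&=\int_\Om D(J_j\ell_j)\cdot Du=-\int_\Om D(J_j\Theta_j)\cdot Du\\
&=-q_j\int_\Om\mathbf e_j\cdot D(J_j\Theta_j)+O(q_j\gamma_j^2)
=q_j\int_\Om\mathbf e_j\cdot D(J_j\ell_j)+O(q_j\gamma_j^2).
\end{align*}
The error is bounded by \eqref{Theta} and \eqref{grad}. The last integrand has integral zero over the half-space $\{\ell_j>0\}$. Between the plane $\{\ell_j=0\}$ and the graph it equals
\[
|\mathbf e_j|^2J_j(x,z_j'\cdot x)+O\big(r^{-n-1}|h-z_j'\cdot x|\big).
\]
Also $J_j(x,z_j'\cdot x)$ is even in $x$. So \eqref{Theta} and \eqref{log} give
\[
\log|A_{j-1}|-\log|A_j|=M_{j,z_j}h+O(\gamma_j^2),
\]
where
\[
M_{j,z}\vp=2\int\big(\vp(x)-\vp(0)\big)J_j(x,z'\cdot x)\,dx .
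\]
Since $2|A_{N+1}|=1+O(\e)$, summation yields
\begin{equation}\label{sum1}
\log(q_k|\mathbf e_k|)=\sum_{k<j\le N+1}\big(M_{j,z_j}h+O(\gamma_j^2)\big)+O(\e).
\end{equation}

\noindent\emph{Step 4: summation over the scales.} For all $j\in\Z$ and $z\in\cZ_3$,
\[
|M_{j,z}\vp_i|+|\partial_zM_{j,z}\vp_i|\le C2^{-|i-j|/2}\beta_i .
\]
For $j\le i$ this follows from the evenness of the kernel and \eqref{size} with $l=2$. For $j>i$ it follows from \eqref{size} with $l=0$ and \eqref{slice2}. Since $|z_i-z_j|\le C2^{|i-j|/4}\gamma_i$, replacing $M_{j,z_j}\vp_i$ by $M_{j,z_i}\vp_i$ costs at most $C2^{-|i-j|/4}\gamma_i^2$.

Next, $\sum_{j\in\Z}M_{j,z}\vp=-\Lambda_{z'}\vp(0)$. The pairs $(i,j)$ with exactly one index in $(k,N+1]$ contribute $O(\e)$ in total, and so does $\Lambda_0\vp_{N+1}$. Thus \eqref{sum1} becomes
\begin{equation}\label{sum2}
\log(q_k|\mathbf e_k|)=-\sum_{k<j\le N}\Lambda_{z_j'}\vp_j(\zeta)+O\Big(\e+\sum_{k<j\le N+1}\gamma_j^2\Big).
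\end{equation}

\noindent\emph{Step 5: freezing the coefficients.} Let $k<j\le N$, so that $\chi_j(\zeta)=1$. Put $d_j=\vp_j-T_{j,z_j(\zeta)}*F_j$, regarded as a function on $\R^n$. By \eqref{size}, for every point $a$,
\[
|\chi_j(a)-1|+|z_j(a)-z_j(\zeta)|\le C\sum_{i>j}\min\{1,2^{-i}|a-\zeta|\}\big(\beta_i(a)+\beta_i(\zeta)\big).
\]
Together with \eqref{kernel} and \eqref{phi}, this gives, for $l\le2$ and every $\zeta'$,
\[
|\nabla^ld_j(\zeta')|\le C2^{j(1-l)}\beta_j(\zeta')\sum_{i>j}\Big(\frac{2^j+|\zeta'-\zeta|}{2^i}\Big)^{1/2}\big(\beta_i(\zeta')+\beta_i(\zeta)\big).
\]
In the integral defining $\Lambda_{z_j'}d_j(\zeta)$, use $l=2$ for displacements smaller than $2^j$ and $l=0$ for the others. With \eqref{slice} and the Cauchy--Schwarz inequality we find
\begin{align*}
|\cL_{z_j}d_j(\zeta)|&\le C\sum_{i>j}2^{(j-i)/2}\Big(\beta_j\beta_i+\int\Psi_j'(x)\,\beta_j(\zeta_x)\big(\beta_i(\zeta_x)+\beta_i\big)\,dx\Big)\\
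&\le C\sum_{i>j}2^{(j-i)/2}\beta_j\beta_i\le C\gamma_j^2,
\end{align*}
where $\zeta_x=\zeta+(x,0)$. Since $\cL_z(T_{j,z}*F_j)=-F_j$ and $z_{j-1}=z_j+\nabla\vp_j$, it follows that at $\zeta$
\[
-\Lambda_{z_j'}\vp_j=F_j+\nabla H(z_j)\cdot\nabla\vp_j+O(\gamma_j^2)=F_j+H(z_{j-1})-H(z_j)+O(\gamma_j^2).
\]
Insert this in \eqref{sum2}. The terms with $H$ telescope, $H(z_N)=O(\e)$, and \eqref{gamma} completes the proof.
\end{proof}

\subsection{The choice of $F$}\label{s:forcing}

We need $F$ to be large where the front meets $\cC$, and also to pay for the errors $C_*\beta_j^2$. Both requirements depend on $F$ itself, so we use a fixed point.

Assume from now on that $|\cC|<pR^n$. Let
\[
E=\{Y:\overline B_1(Y)\subset\cC\},\qquad f(X)=(1-\dist(X,E))_+,
\]
with $f=0$ if $E$ is empty. Then $f$ vanishes outside $\cC$. Given $F$ and the resulting front $h$, put $f_h(\zeta)=f(x,h(\zeta))$. By Lemma~\ref{trap}, $f_h$ is $C$-Lipschitz and $\int f_h\le Cp2^{Nn}$.

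Let $\cM$ be the centered Hardy--Littlewood maximal operator. By Coifman and Rochberg \cite{CR}, $\|\log\cM\phi\|_{\BMO}\le C(n)$ for every nonzero $\phi\in L^1$. So for a small dimensional constant $c_0$ the function
\[
F^0=c_0\e\,\log\max\{1,\cM f_h/p\}
\]
satisfies $\|F^0\|_{\BMO}\le\e/2$. The weak type inequality gives $|\{\cM f_h>pe^s\}|\le C2^{Nn}e^{-s}$, and therefore
\begin{equation}\label{mean}
\avg_{B_{2^N}(\zeta)}F^0\le C\e\qquad\text{for all }\zeta .
\end{equation}
If $f_h(\zeta)=1$, then $\cM f_h\ge1/C$ on $B_1(\zeta)$. We fix $p$ so small that
\begin{equation}\label{big}
f_h(\zeta)=1\quad\Longrightarrow\quad\eta F^0\ge s_*\ \text{ on }B_1(\zeta).
\end{equation}

\begin{lemma}\label{fixed}
There is a bounded continuous $F$ with $\|F\|_{\BMO}\le\e$ such that, for all $\zeta$ and $0\le k\le N$,
\[
\sum_{k<j\le N}\big(F_j-C_*\beta_j^2\big)(\zeta)\ge\avg_{B_{2^k}(\zeta)}F^0-C\e .
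\]
\end{lemma}

\begin{proof}
For every ball $B$ of radius $r$ we have
\begin{equation}\label{carleson}
\avg_B\sum_{2^j\le r}\beta_j^2\le C\e^2,\qquad\operatorname*{osc}_B\sum_{2^j>r}\beta_j^2\le C\e^2,
\end{equation}
where the sums are restricted to $1\le j\le N$. For the first estimate, split $\Psi_j*F_j^2$ into the contributions from $2B$ and from its complement. The former are controlled by \eqref{bmo}, and the latter are at most $C\e^2(2^j/r)^{1/2}$. The second estimate follows from $|\nabla\beta_j^2|\le C2^{-j}\e^2$.

Consider the map
\[
F\mapsto F^0+C_*\sum_{j=1}^N\beta_j^2 .
\]
By \eqref{carleson}, its values have $\BMO$ norm at most $\e/2+C\e^2\le\e$. They are bounded and Lipschitz, with a bound $C'$ that depends on $N$ and $p$ but not on $F$. The functions with $\BMO$ norm at most $\e$, and with supremum and Lipschitz constant at most $C'$, form a convex set that is compact for locally uniform convergence.

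The map is continuous on this set. Indeed, $F_j$, $\beta_j$ and, by downward induction, $\vp_j$ and $\nabla\vp_j$ depend continuously on $F$. The functions $f_h$ are supported in a fixed bounded set, so $f_h$ and $\cM f_h$ depend continuously on $F$ in the uniform norm. The Schauder--Tychonoff theorem gives a fixed point $F$.

For this $F$, we have by \eqref{bmo}
\[
\sum_{k<j\le N}F_j(\zeta)=\avg_{B_{2^k}(\zeta)}F-\avg_{B_{2^N}(\zeta)}F+O(\e).
\]
The second mean is at most $C\e$, by \eqref{mean} and \eqref{carleson}. By \eqref{carleson} again, the first is at least $\avg_{B_{2^k}(\zeta)}F^0+C_*\sum_{k<j\le N}\beta_j(\zeta)^2-C\e^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{density}}

Let $h$ be the front given by Lemma~\ref{fixed}, and take $\theta\le\e/16$, so that $\theta R\le\e R_0$. Consider the points $(X,t)\in Q_R(0)$ with $x_n\le h(x,t)$ and $w(X,t)=0$. By \eqref{touch} and \eqref{top}, they all satisfy $|\zeta|<R_0$ and $|x_n-t|\le C\e R_0$. They form a compact set, which contains $(0,0)$.

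Let $(Y,t_0)$ be such a point with $t_0$ minimal. Write $Y=(y,y_n)$ and $\zeta_0=(y,t_0)$. Since $w$ is nondecreasing in time and $h$ is continuous, we have $y_n=h(\zeta_0)$, and
\[
w(\cdot,t)>0\quad\text{in }\{x_n<h(x,t)\}\cap B_R\qquad\text{for all }-R<t\le t_0 .
\]

Let $0\le k\le N$ and $r=2^k$, and suppose that
\begin{equation}\label{ind}
z_i(\zeta_0)\in\cZ_0\qquad\text{for all }i>k .
\end{equation}
Let $t\in[t_0-r,t_0]$ and $\zeta=(y,t)$. Then $\chi_{k+1}(\zeta)=1$ by \eqref{flat}. The ball $B_{4R_0}(X_*)$ lies in $B_R$, and the function $u$ of Proposition~\ref{flux} lies below $w(\cdot,t)$ by the minimum principle.

Write $z=z_k(\zeta_0)$, $\mathbf e=(z',-1)$ and $\bar F_k=\avg_{B_r(\zeta_0)}F^0\ge0$. We have
\[
z_k(\zeta)=z+O(\e),\qquad h(\zeta)=y_n+z_n(t-t_0)+O(\e r),\qquad\avg_{B_r(\zeta)}F^0=\bar F_k+O(\e).
\]
So Proposition~\ref{flux} and Lemma~\ref{fixed} give
\[
w(X,t)\ge q\big(V(t-t_0)-(X-Y)\cdot\nu'-C\e^{1/n}r\big)\qquad\text{for }|X-Y|\le r,\ \ t_0-r/C\le t\le t_0,
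\]
where
\[
\nu'=-\mathbf e/|\mathbf e|,\qquad V=z_n/|\mathbf e|,\qquad\log q=H(z)+\bar F_k-C\e .
\]
Put $\tilde w(X,t)=q^{-1}w(X,t_0+t/V)$. For a large dyadic constant $C_4$ we then have
\begin{equation}\label{tilde}
\tilde w\ge t-(X-Y)\cdot\nu'-C\e^{1/n}r\ \text{ in }Q_{r/C_4}(Y),\qquad\tilde w(Y,0)=0 .
\end{equation}
By \eqref{scaling}, $\tilde w$ is a supersolution with coefficient
\begin{equation}\label{coef}
\frac gc\,\frac{q^\eta}V\ge\frac gc\exp\big(\Phi(z)+\eta\bar F_k-C\e\big).
\end{equation}
If $\Phi(z)+\eta\bar F_k\ge s_*$, this coefficient is at least $2$, and for small $\e$ Lemma~\ref{fast} contradicts \eqref{tilde}. Hence
\begin{equation}\label{notsafe}
\Phi(z_k(\zeta_0))+\eta\bar F_k<s_* .
\end{equation}
In particular $z_k(\zeta_0)\in\cZ_0$. Since \eqref{ind} holds for $k=N$, downward induction shows that \eqref{tilde}--\eqref{notsafe} hold for all $0\le k\le N$.

For $k=0$, \eqref{notsafe} and \eqref{big} show that $f(Y)<1$. Thus $Y\notin E$.

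On the other hand, take $\theta\le1/(64C_4)$. Every dyadic $L\in[4/\delta,\theta R]$ then has the form $2^k/(2C_4)$ with $0\le k\le N$. The coefficient \eqref{coef} is at least $g/((1+\delta)c)$ for small $\e$. Also $|\nu'-e_n|\le|z'|\le\delta/8$. If $|X_1-Y|\le1$, then \eqref{tilde} gives in $Q_L(X_1)$
\[
\tilde w\ge t-(X-X_1)\cdot e_n-1-\tfrac\delta4L-C\e^{1/n}L\ge t-(X-X_1)\cdot e_n-\delta L .
\]
Moreover $\tilde w(Y,0)=0$ and $|Y-X_1|\le\delta L$. So $X_1\in\cC$ for all $X_1\in\overline B_1(Y)$, that is, $Y\in E$. This contradiction proves that $|\cC|\ge pR^n$. \qed

\section{Convergence of $v$ and the free boundary}

We can now state and prove the main result.

\begin{theorem}\label{main}
Let $n\ge2$ and $\eta>0$, and let $g$ satisfy \eqref{assump}. There is a bounded convex domain $W\ni0$, depending only on $n$, $\eta$ and the law of $g$, such that almost surely the solution of \eqref{HS} has the following properties, with $R(t)$ given by \eqref{R}.
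\begin{enumerate}
\item[(a)] For every $\e\in(0,1)$ and all large $t$,
\[
(1-\e)R(t)W\subset\Om_t\subset(1+\e)R(t)W .
\]
In particular $\partial\Om_t/R(t)\to\partial W$ in the Hausdorff distance.
\item[(b)] The functions $v^t$ of \eqref{rescaled} converge to $G_{\rho(\sigma)W}(x)$ as $t\to\infty$, locally uniformly in $(\R^n\setminus\{0\})\times(-\alpha,\infty)$.
\end{enumerate}
If $g(x,\nu)$ and $g(Ox,O\nu)$ have the same law for every rotation $O$, then $W$ is a ball.
\end{theorem}

Fix $\omega$ as in Corollary~\ref{ergodic}. The next two propositions are the two inequalities that give \eqref{limit} its weak meaning.

\begin{proposition}\label{inner}
Let $U\subset W_*$ be a smooth bounded convex domain containing the origin. Let $x_0\in\partial U\setminus W_*$, and let $\nu$ be the outer normal there. Then
\[
x_0\cdot\nu\ge\bar g(\nu)\,|DG_U(x_0)|^\eta .
\]
\end{proposition}

\begin{proof}
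Put $q=|DG_U(x_0)|>0$ and $V=x_0\cdot\nu>0$, and suppose that $c=Vq^{-\eta}<\bar g(\nu)$. Let $\theta$ be given by Corollary~\ref{ergodic}(a). Since $x_0\notin W_*$, there are $t_j\to\infty$ and $x_j\to x_0$ with $v^{t_j}(x_j,0)=0$. By Lemma~\ref{limits}(a) and Taylor's formula, near $(x_0,0)$,
\[
v^{t_j}(x,\sigma)\ge q\big(V\sigma-(x-x_0)\cdot\nu\big)-C\big(|x-x_0|^2+\sigma^2\big)-o(1).
\]
Put $R_j=R(t_j)$ and
\[
w_j(X,t)=\frac{R_j}q\,v^{t_j}\Big(\frac X{R_j},\frac t{VR_j}\Big).
\]
By \eqref{scaling} this is a supersolution with coefficient $g/c$ outside $K$. For a small fixed $r$ and all large $j$, it satisfies \eqref{touch} in $Q_{rR_j}(R_jx_j)$. This contradicts Corollary~\ref{ergodic}(a).
\end{proof}

Let $D_0$ be the interior of the convex hull of $W^*$, and write $G=G_{D_0}$. For $s\ge0$ let $D_s=\{G>s\}$, and let $h_s(\nu)=\sup_{x\in D_s}x\cdot\nu$. For $s>0$ we have $0<h_s<h_0$, and we put
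\[
q_s(\nu)=\frac s{h_0(\nu)-h_s(\nu)} .
\]
The maximum principle in $D_0\cap\{x\cdot\nu>h_s(\nu)\}$ gives
\begin{equation}\label{slab}
G(x)\le q_s(\nu)\big(h_0(\nu)-x\cdot\nu\big)_+\qquad\text{for }x\cdot\nu\ge h_s(\nu).
\end{equation}

\begin{proposition}\label{outer}
For all $s>0$ and all $\nu$ we have $h_0(\nu)\le\bar g(\nu)\,q_s(\nu)^\eta$.
\end{proposition}

\begin{proof}
We omit the argument $\nu$. Suppose that the inequality fails. Choose $c>\bar g$ and $q>q_s$ with $V:=cq^\eta<h_0$. Fix $A>2$ with $\overline D_0\subset B_{A/2}$.

\medskip\noindent\emph{Step 1: a slower plane.} Put $b_0=(h_0+h_s)/2$ and $U=B_A\cap\{x\cdot\nu>b_0\}$. For small $\sigma_0>0$ and a much smaller $a>0$, let $b=h_0-a$ and
\[
\Pi(x,\sigma)=q\,(b+V\sigma-x\cdot\nu).
\]
By \eqref{slab}, for $|\sigma|\le\sigma_0$ and $x\cdot\nu\ge b_0$,
\[
G_{\rho(\sigma)D_0}(x)\le\rho(\sigma)^{1-n}q_s\big(\rho(\sigma)h_0-x\cdot\nu\big)_+ .
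\]
Since $V<h_0$ and $\rho'(0)=1$, we may assume that $\rho(-\sigma_0)h_0<b-V\sigma_0$. Since $q>q_s$, it follows that $\Pi>G_{\rho(\sigma)D_0}$ at all points of the parabolic boundary of $U\times(-\sigma_0,0]$ with $x\in\rho(\sigma)\overline D_0$. By compactness and Lemma~\ref{limits}(b), there is $\e_0>0$ such that, for large $t$,
\begin{equation}\label{order}
v^t\le(\Pi-\e_0)_+\qquad\text{near the parabolic boundary of }U\times(-\sigma_0,0].
\end{equation}

\noindent\emph{Step 2: the pressure vanishes ahead of the plane.} Let $\delta$ be small and $R=R(t)$. Let $L$ be dyadic with $A'R\le L<2A'R$, where $A'=4A+2V\sigma_0$, and put $\ell=\delta L/R$. Consider any $x$ with $x\cdot\nu=b$ and $|x|\le3A/4$. By Corollary~\ref{ergodic}(b), there is a $(\nu,c,\delta)$-contact point $R\tilde x$ at scale $L$ with $|\tilde x-x|=o(1)$, uniformly in $x$. Let $w_0$ be the supersolution attached to it, and put
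\[
w(y,\sigma)=\frac qR\,w_0\big(Ry,R(V\sigma-\ell)\big).
\]
By \eqref{scaling}, this is a supersolution with coefficient $g(Ry,\cdot)$ in a cylinder containing $\overline U\times[-\sigma_0,0]$. It satisfies $w\ge\Pi-2q\ell-o(1)$. For small $\delta$ and large $t$, \eqref{order} and Lemma~\ref{minimal}(b) therefore give $v^t(\cdot,0)\le w(\cdot,0)$ in $U$.

By Lemma~\ref{small}, the mean of $w(\cdot,0)$ over $B_\ell(\tilde x-5\ell\nu)$ is at most $C\ell$, with $C$ independent of $\delta$. Lemma~\ref{minimal}(a) then gives $v^t(x-5\ell\nu,0)\le C\ell$. The rest of the plane $\{y\cdot\nu=b-5\ell\}$ is dry, by Lemma~\ref{limits}(b). So $v^t(\cdot,0)\le C\delta$ on this plane and, by the maximum principle, beyond it. Since $\delta$ is arbitrary and $v^t$ is nondecreasing in $\sigma$,
\begin{equation}\label{vanish}
v^t\to0\qquad\text{uniformly on }\{x\cdot\nu\ge b\}\times[-\sigma_0,0].
\end{equation}

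\noindent\emph{Step 3: the front stays near the plane.} Choose $\e>0$ with $M\e^\eta\sigma_0<a/4$. The function
\[
\e\big(b+\tfrac a2+M\e^\eta(\sigma+\sigma_0)-x\cdot\nu\big)_+
\]
is a classical supersolution. We compare it with $v^t$ in $(B_A\cap\{x\cdot\nu>b+a/4\})\times[-\sigma_0,0]$. For large $t$, $v^t$ vanishes on the bottom of this cylinder and near $|x|=A$. Near the flat side the comparison holds by \eqref{vanish}. Lemma~\ref{minimal}(b) shows that $v^t(x,0)=0$ for $x\cdot\nu\ge h_0-a/4$ and all large $t$. Hence $W^*\subset\{x\cdot\nu\le h_0-a/4\}$, which contradicts the definition of $h_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $s>0$. The set $D_s$ is convex. Indeed, the capacitary potential of a convex ring has convex superlevel sets \cite{G,L}, and $G$ is a limit of multiples of the potentials of $D_0\setminus\overline B_r$ as $r\to0$.

Let $x_1\in\partial D_s$ have supporting normal $\nu$. Then equality holds in \eqref{slab} at $x_1$. Differentiating in the direction $\nu$, we find
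\begin{equation}\label{hopf}
|DG(x_1)|\ge q_s(\nu)>0 .
\end{equation}
In particular $\partial D_s$ is smooth.

Let $\mu>0$ be the largest number with $\mu D_s\subset W_*$. There is $x_1\in\partial D_s$ with $\mu x_1\notin W_*$; let $\nu$ be the normal at $x_1$. In $\mu D_s$ we have $G_{\mu D_s}(x)=\mu^{2-n}(G(x/\mu)-s)$. Proposition~\ref{inner}, \eqref{hopf} and Proposition~\ref{outer} give
\[
\mu h_s(\nu)\ge\bar g(\nu)\big(\mu^{1-n}q_s(\nu)\big)^\eta\ge\mu^{(1-n)\eta}h_0(\nu).
\]
Since $h_s<h_0$, it follows that $\mu>1$. Thus $D_s\subset W_*$ for every $s>0$, and so
\[
D_0\subset W_*\subset W^*\subset\overline D_0 .
\]
This proves (a) with $W=D_0$, and (b) follows from Lemma~\ref{limits}.

The last argument uses only the conclusion of Proposition~\ref{inner} for $W_*$ and that of Proposition~\ref{outer} for $D_0$. It therefore applies when $W_*$ and $D_0$ come from different realizations $\omega$, or from different sets $K$ and $\Om_0$, as long as $\bar g$ is the same. So $W$ is determined by $n$, $\eta$ and $\bar g$, and hence by the law of $g$. Finally, rotating the medium and the data rotates $W$. If the law is rotation invariant, then $W$ is rotation invariant, and being convex it is a ball.
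\end{proof}

\begin{remark}
The proof uses only that $v\in\cS$ and that $v$ satisfies Lemma~\ref{minimal}. The conclusion therefore holds for every solution with these two properties, and it does not depend on a uniqueness theorem for \eqref{HS}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AC} S. Armstrong and P. Cardaliaguet, Stochastic homogenization of quasilinear Hamilton--Jacobi equations and geometric motions, \emph{J. Eur. Math. Soc.} 20 (2018), 797--864.

\bibitem{CSW} L. A. Caffarelli, P. E. Souganidis and L. Wang, Homogenization of fully nonlinear, uniformly elliptic and parabolic partial differential equations in stationary ergodic media, \emph{Comm. Pure Appl. Math.} 58 (2005), 319--361.

\bibitem{CR} R. R. Coifman and R. Rochberg, Another characterization of BMO, \emph{Proc. Amer. Math. Soc.} 79 (1980), 249--254.

\bibitem{EJ} C. M. Elliott and V. Janovsk\'y, A variational inequality approach to Hele-Shaw flow with a moving boundary, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 88 (1981), 93--107.

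\bibitem{FS} W. M. Feldman and P. E. Souganidis, Homogenization and non-homogenization of certain non-convex Hamilton--Jacobi equations, \emph{J. Math. Pures Appl.} 108 (2017), 751--782.

\bibitem{G} R. M. Gabriel, A result concerning convex level surfaces of 3-dimensional harmonic functions, \emph{J. London Math. Soc.} 32 (1957), 286--294.

\bibitem{HSh} A. Henrot and H. Shahgholian, Existence of classical solutions to a free boundary problem for the $p$-Laplace operator: (I) the exterior convex case, \emph{J. Reine Angew. Math.} 521 (2000), 85--97.

\bibitem{JKO} V. V. Jikov, S. M. Kozlov and O. A. Oleinik, \emph{Homogenization of Differential Operators and Integral Functionals}, Springer, 1994.

\bibitem{K07} I. C. Kim, Homogenization of the free boundary velocity, \emph{Arch. Ration. Mech. Anal.} 185 (2007), 69--103.

\bibitem{KM} I. C. Kim and A. Mellet, Homogenization of a Hele-Shaw problem in periodic and random media, \emph{Arch. Ration. Mech. Anal.} 194 (2009), 507--530.

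\bibitem{KoM} V. Kozlov and V. Maz'ya, Asymptotic formula for solutions to elliptic equations near the Lipschitz boundary, \emph{Ann. Mat. Pura Appl.} 184 (2005), 185--213.

\bibitem{L} J. L. Lewis, Capacitary functions in convex rings, \emph{Arch. Ration. Mech. Anal.} 66 (1977), 201--224.

\bibitem{NPW} L. Niemeyer, L. Pietronero and H. J. Wiesmann, Fractal dimension of dielectric breakdown, \emph{Phys. Rev. Lett.} 52 (1984), 1033--1036.

\bibitem{P11} N. Po\v z\'ar, Long-time behavior of a Hele-Shaw type problem in random media, \emph{Interfaces Free Bound.} 13 (2011), 373--395.

\bibitem{P15} N. Po\v z\'ar, Homogenization of the Hele-Shaw problem in periodic spatiotemporal media, \emph{Arch. Ration. Mech. Anal.} 217 (2015), 155--230.

\bibitem{QV} F. Quir\'os and J. L. V\'azquez, Asymptotic convergence of the Stefan problem to Hele-Shaw, \emph{Trans. Amer. Math. Soc.} 353 (2001), 609--634.

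\bibitem{St} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

\bibitem{TZ1} O. Turanova and Y. P. Zhang, A Hele-Shaw problem with interior and free boundary oscillation: well-posedness and homogenization, arXiv:2508.13441.

\bibitem{TZ2} O. Turanova and Y. P. Zhang, Well-posedness of a Hele-Shaw problem in general dimensions, arXiv:2607.20395.

\bibitem{U} A. Uchiyama, A constructive proof of the Fefferman--Stein decomposition of $\mathrm{BMO}(\R^n)$, \emph{Acta Math.} 148 (1982), 215--241.

\bibitem{Z} B. Ziliotto, Stochastic homogenization of nonconvex Hamilton--Jacobi equations: a counterexample, \emph{Comm. Pure Appl. Math.} 70 (2017), 1798--1809.

\end{thebibliography}

\end{document}
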